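\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\heading}[1]{\medskip\par\noindent{\bf #1}}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\interior}{Int}

\begin{document}

\title{Nerves of good covers are unrecognizable\\ already in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite family of open sets in $\R^d$ is a \emph{good cover} if all its
nonempty intersections are contractible. Tancer and Tonkonog proved that for
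$d\ge5$ no algorithm recognizes the nerves of such families. Their proof rests
on the unrecognizability of the $d$-sphere, which is open for $d=4$. We prove
that nerves of good covers are unrecognizable for every $d\ge4$, even among
complexes of dimension $d-1$. The same holds for acyclic covers and for covers
by balls. The proof also shows that embeddability of $3$-dimensional complexes
into $\R^4$ is undecidable.

As a supplementary result, we reduce Hilbert's tenth problem over $\Q$ both to
the recognition of nerves of good covers and to embeddability, for
$k$-dimensional complexes in $\R^d$ with $d\ge5$ and
$\frac{2d-2}3\le k\le d-2$.
\end{abstract}

\section{Introduction}

Helly's theorem and its relatives restrict the ways in which convex sets in
$\R^d$ can intersect. Many of these restrictions survive when convexity is
replaced by a topological condition on the intersections; see the
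survey~\cite{survey}. This paper is about deciding which intersection patterns
such a condition allows.

\heading{Nerves and topological $d$-representability.}
The \emph{nerve} of a finite family of nonempty sets is the simplicial complex
whose faces are the subfamilies with a common point.

\begin{definition}
A finite family of open sets in $\R^d$ is a \emph{good cover} if every nonempty
intersection of one or more of its members is contractible. It is a \emph{cover
by balls} if these intersections are homeomorphic to the open $d$-ball, and an
\emph{acyclic cover} if they have the integral homology of a point. A complex is
\emph{topologically $d$-representable} if it is isomorphic to the nerve of a
good cover in $\R^d$.
\end{definition}

Covers by balls are good, and good covers are acyclic. Nerves of convex sets in
$\R^d$ can be recognized by an algorithm (see~\cite{survey}). Tancer and
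Tonkonog showed that this fails for all three topological notions.

\begin{theorem}[\cite{TT}]
\label{t:tt}
For each $d\ge5$, no algorithm decides whether a given $d$-dimensional complex
is topologically $d$-representable. The same holds for nerves of covers by balls
and of acyclic covers.
\end{theorem}

To our knowledge, neither the bound on $d$ nor the dimension of the complexes
has been lowered since. The bound $d\ge5$ comes from Novikov's theorem that the
$d$-sphere is unrecognizable. Recognition of $S^4$ is still open, as is the
related triviality problem for \emph{balanced} group presentations, those with
equally many generators and relators; see~\cite{KLR} for recent progress. We
reach dimension four without solving either problem.

\begin{theorem}[main result]
\label{t:main}
For each $d\ge4$, no algorithm decides whether a given $(d-1)$-dimensional
complex is topologically $d$-representable. The same holds for nerves of covers
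by balls and of acyclic covers.
\end{theorem}

\heading{Embeddability.}
Consider the problem of deciding whether a $k$-dimensional complex embeds
piecewise linearly (PL) into $\R^d$. It is decidable for $d=3$~\cite{MSTW} and
in the \emph{metastable range} $k\le\frac{2d-3}3$~\cite{CKV}. Matou\v{s}ek,
Tancer and Wagner~\cite{MTW} proved it undecidable for $d\ge5$ and
$k\in\{d-1,d\}$. For $d=4$ and $k=2,3,4$ they proved NP-hardness and left
decidability open. Our construction settles two of these three cases.

\begin{theorem}
\label{t:embed}
No algorithm decides whether a given $3$-dimensional complex embeds into $\R^4$,
and none decides this for a given triangulated compact $4$-manifold with
boundary. This holds for PL as well as for topological embeddings.
\end{theorem}

\heading{Complexes of smaller dimension.}
Tancer and Tonkonog asked for which pairs $(k,d)$ topological
$d$-representability is decidable for complexes of dimension at most
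$k$~\cite[Question~7.2]{TT}. For $k\le d-2$ we use a second construction.

\begin{theorem}
\label{t:rational}
Let $d\ge5$ and $\frac{2d-2}3\le k\le d-2$. From a polynomial $p$ with integer
coefficients, in any number of variables, one can compute a $k$-dimensional
complex $K$ such that the following are equivalent: $p$ has a rational zero; $K$
PL embeds into $\R^d$; $K$ is topologically $d$-representable.
\end{theorem}

A recent preprint of OpenAI~\cite{OAI} presents a proof that the existence of a
rational zero is undecidable. We use this statement only as the hypothesis of
the next corollary, which is immediate from Theorems~\ref{t:main},
\ref{t:embed}, \ref{t:rational} and~\cite{MTW}.

\begin{corollary}
\label{c:range}
Assume the negative solution of Hilbert's tenth problem over $\Q$. Let $d\ge4$,
$k\ge\frac{2d-2}3$ and $(k,d)\ne(2,4)$. Then topological $d$-representability
and PL embeddability into $\R^d$ are both undecidable for complexes of dimension
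at most $k$.
\end{corollary}

For $d\ge5$ these are all the pairs outside the metastable range. Undecidability
of embeddability for $8\le d\le\frac{3k+1}2$ was announced by Filakovsk\'y,
Wagner and Zhechev~\cite{FWZ}. Skopenkov~\cite{Sk} found a gap in their proof: a
linking number that should equal $\pm1$ is only known to be odd. He restated the
claim as a conjecture and suggested variants of the Diophantine problem that
might repair it. Our proof of Theorem~\ref{t:rational} follows the strategy
of~\cite{FWZ}, but it only needs this linking number to be nonzero.

\section{Preliminaries}
\label{s:prelim}

We use~\cite{Hatcher} for algebraic topology and~\cite{RS} for general position,
regular neighborhoods and handles.

\heading{Simplicial complexes.}
Simplicial complexes are finite, and we often identify them with their geometric
realizations. The vertices of the barycentric subdivision $\sd L$ are the
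nonempty faces of $L$. A subcomplex $A\subseteq L$ is \emph{induced} if it
contains every face of $L$ whose vertices all lie in $A$. In this case
$|L|\setminus|A|$ deformation retracts to the subcomplex induced on the
remaining vertices. A continuous map $|L|\to\R^d$ is \emph{weakly injective} if
disjoint faces have disjoint images.

\begin{theorem}[\cite{TT}]
\label{t:tools}
\textup{(a)} A complex that PL embeds into $\R^d$ is the nerve of a cover by
balls in $\R^d$.

\textup{(b)} If $\sd L$ is topologically $d$-representable, then there is a
weakly injective map $|L|\to\R^d$.
\end{theorem}

Part (a) is Theorem~3.3 of~\cite{TT}. Part (b) is derived from Lemma~6.5 in the
proof of Theorem~6.1 there, without using the restriction on dimensions.

\heading{The nerve theorem for acyclic covers.}
Let $(U_v)$ be an acyclic cover with nerve $K$. For an induced subcomplex
$A\subseteq K$ put $W(A):=\bigcup_{v\in A}U_v$. The next lemma is essentially
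contained in~\cite[Appendix~A]{TT}.

\begin{lemma}
\label{l:nerve}
There are maps $W(A)\to|A|$ that commute with inclusions up to homotopy and
induce isomorphisms in homology. For connected $A$ they are surjective on
fundamental groups.
\end{lemma}

\begin{proof}
Let $U_\sigma:=\bigcap_{v\in\sigma}U_v$, and let $\Delta(A)$ be glued from the
products $|\sigma|\times U_\sigma$, $\sigma\in A$. Its projections to $W(A)$ and
to $|A|$ commute with inclusions. The first is a homotopy
equivalence~\cite[Proposition~4G.2]{Hatcher}. Filter the second by the skeleta
of $A$. As each $U_\sigma$ is acyclic, it induces isomorphisms on the relative
homology of consecutive stages, and hence on homology. Finally, every edge loop
in $A$ lifts to $\Delta(A)$ up to reparametrization, because the sets $U_v$ are
path connected.
\end{proof}

\heading{Alexander duality.}
Let $d\ge2$ and let $\emptyset\ne W\subsetneq S^d$ be open. Alexander duality
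with \v{C}ech cohomology~\cite[Chapter~6]{Spanier} gives
\begin{equation}
\label{e:ad}
H_{d-1}(W;\Z_2)\cong
\{\text{locally constant maps }S^d\setminus W\to\Z_2\}/\text{constants}.
\end{equation}
Inclusion of open sets corresponds to restriction of maps. In particular, if the
left side has finite dimension $h$, then $S^d\setminus W$ has exactly $h+1$
components.

\heading{Andrews--Curtis moves.}
Such a move replaces one relator of a presentation by its inverse, by a
conjugate, or by its product with another relator. A sequence of moves can
replace a relator by any word that equals it modulo the other relators. A
balanced presentation is \emph{AC-trivial} if its relators can be turned into
its generators by these moves.

\begin{theorem}[Andrews--Curtis~\cite{AC}]
\label{t:ac}
Let $N$ be an orientable PL manifold of dimension at least $5$ built from one
$0$-handle, some $1$-handles and some $2$-handles. If the presentation read from
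the attaching circles is AC-trivial, then $N$ is a PL ball.
\end{theorem}

We recall the reason. The moves are realized by changes of orientations and base
paths and by handle slides. Afterwards the attaching circles are homotopic to
circles running once over the respective $1$-handles. They lie in a manifold of
dimension at least $4$, so they are also isotopic to those circles. The handles
then cancel, whatever the framings are.

\section{The proof method}
\label{s:method}

As in~\cite{MTW,TT}, we construct complexes that either PL embed into $\R^d$ or
are excluded by the Seifert--van~Kampen theorem. Those papers puncture a single
homology sphere. We use a manifold $X$ with many boundary components, each of
which can be filled in infinitely many ways, indexed by an integer. A vector of
integers gives the sphere exactly when it solves a prescribed system of
equations. So each individual filling is easy to test, and what is undecidable
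is the existence of a suitable one.

\heading{Exponential systems.}
An \emph{exponential system} $\E$ consists of $m\ge1$ equations in integer
unknowns $n_1,\dots,n_r$, each of one of the forms
\[
n_i=1,\qquad n_i+n_j=n_h,\qquad 2^{n_i}n_j=n_h .
\]
The following lemma is due to B\"uchi and Senger~\cite{BS} for unknowns in the
natural numbers. Ganardi, Lohrey and Zetzsche~\cite{GLZ} applied it to exponent
equations in Baumslag--Solitar groups, and we use the same kind of encoding.

\begin{lemma}
\label{l:exp}
No algorithm decides whether an exponential system has a solution.
\end{lemma}

\heading{The presentation.}
Take generators $a,t,s,c,y,z,x_1,\dots,x_r$. To equations of the three forms
assign, respectively, the words
\[
x_ia^{-1},\qquad x_ix_jx_h^{-1},\qquad
(sx_is^{-1})\,x_j\,(sx_is^{-1})^{-1}x_h^{-1}.
\]
Let $w_1,\dots,w_m$ be the words assigned to the equations of $\E$, and put
\[
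u:=\prod_{j=1}^m t^j\,w_jcw_j^{-1}c^{-1}\,t^{-j}.
\]
Let $\PP$ be the presentation with these $r+6$ generators and the six relations
\begin{gather}
tat^{-1}=a^2,\qquad sas^{-1}=t, \label{e:bg}\\
y=u,\qquad z^2yz^{-1}=t^mut^{-m},\qquad z^3yz^{-3}=s,\qquad z^4yz^{-4}=c.
\label{e:ar}
\end{gather}
For $n\in\Z^r$, adding the relations $x_i=a^{n_i}$ gives a balanced presentation
$\PP_n$. Let $\Gamma$ and $\Gamma_n$ be the groups presented by $\PP$ and
$\PP_n$.

\begin{proposition}
\label{p:group}
\textup{(a)} The abelianization of $\Gamma$ is free abelian with basis
$x_1,\dots,x_r$, and $a$ vanishes in it.

\textup{(b)} If $n$ solves $\E$, then $\PP_n$ is AC-trivial.

\textup{(c)} If $n$ does not solve $\E$, then $\Gamma_n$ is nontrivial.
\end{proposition}

The relations~\eqref{e:bg} define the Baumslag--Gersten group,
and~\eqref{e:ar} is a version of the Adian--Rabin construction
(see~\cite{Miller}). Related balanced presentations of the trivial group were
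found by Lishak~\cite{Lishak} and Bridson~\cite{Bridson}. Lishak and
Nabutovsky~\cite{LN} built complicated $4$-spheres from them.

\heading{The manifold.}
Fix $d\ge4$. Let $N_0$ be the boundary connected sum of $r+6$ copies of
$S^1\times D^d$, so that $\pi_1(\partial N_0)$ is free on our generators. In
$\partial N_0$ choose six circles and $r$ wedges of two circles
$\Theta_1,\dots,\Theta_r$, all PL embedded and pairwise disjoint. The six
circles represent the relators of $\PP$. The two loops of $\Theta_i$, joined to
the base point by a common path, represent $a$ and $x_i$.

Attach $2$-handles to $N_0$ along the six circles, with arbitrary framings, and
call the result $N$. Let $R_i\subset\partial N$ be small disjoint regular
neighborhoods of the graphs $\Theta_i$, away from the $2$-handles, and set
\[
X:=\partial N\setminus\bigcup_{i=1}^r\interior R_i,\qquad B_i:=\partial R_i .
\]
The manifold $N$ arises from a collar of $\partial N$ by adding handles of index
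at least $d-1\ge3$, and the graphs $\Theta_i$ have codimension at least $3$ in
$\partial N$. Hence $X$ is connected and $\pi_1(X)=\pi_1(N)=\Gamma$. For the
same reason $B_i\simeq R_i\setminus\Theta_i$ is connected and
$\pi_1(B_i)=\pi_1(R_i)$. This group is free on two elements $\alpha_i,\xi_i$,
which map to $a,x_i\in\Gamma$ for a suitable base path.

\heading{The complex.}
A PL triangulation of $X$ can be computed from $\E$, as in the proof of Markov's
theorem (see~\cite{FHK}). One draws the curves as rational polygons in general
position, subdivides, and takes derived neighborhoods. The neighborhood of each
of the six circles is PL homeomorphic to $S^1\times D^{d-1}$. Any such
homeomorphism will do for attaching the handle, and one is found by a search
through subdivisions.

Let $T$ be the barycentric subdivision of this triangulation, let $L$ be the
$(d-1)$-skeleton of $T$, and put $K:=\sd L$.

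\begin{proposition}
\label{p:yes}
If $\E$ has a solution, then $X$ PL embeds into $\R^d$.
\end{proposition}

\begin{proposition}
\label{p:no}
If $K$ is the nerve of an acyclic cover in $\R^d$, then $\E$ has a solution.
\end{proposition}

\begin{proposition}
\label{p:top}
If $K$ embeds topologically into $\R^d$, then $\E$ has a solution.
\end{proposition}

Section~\ref{s:yes} contains the proofs of Lemma~\ref{l:exp} and
Propositions~\ref{p:group} and~\ref{p:yes}. Proposition~\ref{p:no} is proved in
Section~\ref{s:no}, and its variant, Proposition~\ref{p:top}, in
Appendix~\ref{a:top}.

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:embed}]
If $\E$ is solvable, then $X$ and $K\subset X$ PL embed into $\R^d$. By
Theorem~\ref{t:tools}(a), $K$ is then the nerve of a cover by balls, which is
also good and acyclic. If $\E$ is not solvable, then $K$ is not the nerve of a
cover of any of the three kinds, and neither $K$ nor $X$ embeds topologically
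into $\R^d$. An algorithm for any of the problems in the two theorems would
therefore contradict Lemma~\ref{l:exp}.
\end{proof}

\section{Solvable systems give embeddable complexes}
\label{s:yes}

\heading{Arithmetic.}
We include a proof of Lemma~\ref{l:exp} in the form that we use.

\begin{proof}[Proof of Lemma~\ref{l:exp}]
By Matiyasevich's theorem~\cite{Mat}, solvability in nonnegative integers is
undecidable for systems of equations of the forms $x=1$, $x+y=z$ and $xy=z$. By
naming intermediate results, an exponential system can express any equation
built from $1$, addition, subtraction and multiplication by $2^x$ with $x\ge0$.
It can also express $x\ge0$, which says that $2^x\cdot1$ is an integer.

It remains to express $xy=z$ for $x,y,z\ge0$. Put $q:=x+y+z+1$ and $D:=2^q-1$.
Then $0\le xy,z<D$, and multiplication by $D$ is expressible. We claim that
$xy=z$ if and only if there are integers $e\ge0$, $h$, $h'$ with
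\[
2^e-1=xD+hD^2,\qquad 2^ey-y=zD+h'D^2 .
\]
These equations give $xy\equiv z\pmod D$, hence $xy=z$. Conversely, if $xy=z$,
take $e:=qx$ and use $2^e=(1+D)^x\equiv1+xD\pmod{D^2}$.
\end{proof}

\heading{Groups.}
Let $A:=\langle a,t\mid tat^{-1}=a^2\rangle=\Z[\frac12]\rtimes\Z$. This is the
group of affine maps of the line generated by the unit translation $a$ and the
doubling $t$. The group $G$ with generators $a,t,s$ and relations~\eqref{e:bg}
is an HNN extension of $A$, so it contains $A$.

Substitute $x_i=a^{n_i}$. Then $sx_is^{-1}=t^{n_i}$ in $G$, and the three kinds
of words $w_j$ become the translations by
\[
n_i-1,\qquad n_i+n_j-n_h,\qquad 2^{n_i}n_j-n_h .
\]
Thus each of $w_1,\dots,w_m$ becomes an element of $\Z[\frac12]\subset A$, which
is trivial exactly when $n$ satisfies the corresponding equation.

\begin{proof}[Proof of Proposition~\ref{p:group}]
(a) The word $u$ is a product of commutators. After abelianizing, the six
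relations are therefore equivalent to $a=t=y=z=s=c=0$.

(b) We have $u=1$ modulo~\eqref{e:bg} and the relations $x_i=a^{n_i}$. So the
four relators in~\eqref{e:ar} can be replaced, one after another, by $y$, $z$,
$s$ and $c$. Now $s=1$ and $sas^{-1}=t$ give $t=a$, which lets us replace the
relator $tat^{-1}a^{-2}$ by $a$. Then we replace $sas^{-1}t^{-1}$ by $t$, and
each $x_ia^{-n_i}$ by $x_i$.

(c) Eliminate the generators $x_i$. Then $\Gamma_n$ is the quotient of the free
product of $G*\langle c\rangle$ and the free group $\langle y,z\rangle$
by~\eqref{e:ar}. We show that the four left sides in~\eqref{e:ar} freely
generate a subgroup of $\langle y,z\rangle$, and that the four right sides
freely generate a subgroup of $G*\langle c\rangle$. Then $\Gamma_n$ is an
amalgamated free product, so it contains $G$.

The left sides have the form $z^iyz^{-i'}$, where the four values of $i$ are
distinct and so are the four values of $i'$. Hence no letter $y^{\pm1}$ cancels
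in a reduced product of these elements and their inverses.

For the right sides write $c_g:=gcg^{-1}$. The kernel of
$G*\langle c\rangle\to G$ is free on the elements $c_g$, $g\in G$. The elements
$s^ig$ with $i\in\Z$ and $g\in A$ are pairwise distinct, as the exponent sum of
$s$ shows. Hence $s$ and the elements $c_g$, $g\in A$, freely generate a free
group $F$. Indeed, a relation among them has exponent sum zero in $s$, so it
can be rewritten as a relation among the elements $s^ic_gs^{-i}=c_{s^ig}$.

Say that $c_g$ has \emph{level} $j$ if $g\in t^j\Z[\frac12]$. Then $c$ has level
$0$, and
\[
u=\prod_{j=1}^m c_{t^jw_j}\,c_{t^j}^{-1},
\]
where the $j$th factor involves only level $j$. Some $w_j$ is nontrivial, so
$u\ne1$. Its conjugate $t^mut^{-m}$ involves only the levels $m+1,\dots,2m$.
Thus $s$, $c$, $u$ and $t^mut^{-m}$ are nontrivial words in pairwise disjoint
subsets of a basis of $F$, and they freely generate a subgroup.
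\end{proof}

\heading{Filling the boundary.}
A solution tells us which handles to add to $N$.

\begin{proof}[Proof of Proposition~\ref{p:yes}]
Let $n$ be a solution. For each $i$, attach a $2$-handle to $N$ inside
$\interior R_i$, along an embedded circle representing $\xi_i\alpha_i^{-n_i}$.
The presentation of the resulting handlebody is $\PP_n$. By
Proposition~\ref{p:group}(b) and Theorem~\ref{t:ac}, it is a PL $(d+1)$-ball.
The new handles do not touch $X$. Thus $X$ is a proper compact subpolyhedron of
a PL $d$-sphere, and it PL embeds into $\R^d$.
\end{proof}

\section{An acyclic cover yields a solution}
\label{s:no}

In this section we prove Proposition~\ref{p:no}. Fix an acyclic cover in
$\R^d\subset S^d$ with nerve $K$, and let $W:=W(K)$ be its union. We identify
the homology of $W(A)$ with that of $A$ by Lemma~\ref{l:nerve}. Note that
$\pi_1(K)=\pi_1(X)=\Gamma$.

\heading{Plan of the proof.}
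First we match the components of $S^d\setminus W$ with the boundary components
and the $d$-simplices of $T$. Then we read an integer $n_i$ from the component
matched with $B_i$. Finally we show that $\Gamma_n$ is a quotient of
$\pi_1(S^d)$.

\heading{First step. Walls and holes.}
A \emph{wall} is one of the manifolds $B_i$ or the boundary of a $d$-simplex of
$T$. A \emph{hole} is a component of $S^d\setminus W$. Every wall $B$ is a
closed connected $(d-1)$-manifold. It is an induced subcomplex of $L$, because
$T$ is a barycentric subdivision. Let $B^0$, $B^+$ and $B^-$ be the subcomplexes
of $K=\sd L$ induced on the faces of $L$ that have, respectively, all, at least
one, and none of their vertices in $B$. Thus $B^0=\sd B$, and no edge of $K$
joins $B^0$ to $B^-$. Consequently
\[
W=W(B^+)\cup W(B^-),\qquad W(B^0)\cap W(B^-)=\emptyset .
\]

\begin{claim}
\label{c:walls}
\textup{(a)} The inclusion $B^0\subseteq B^+$ is a homotopy equivalence.

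\textup{(b)} The complex $B^-$ is nonempty and connected.

\textup{(c)} The number of walls is $\dim H_{d-1}(K;\Z_2)+1$.
\end{claim}

\begin{proof}
(a) The map $\tau\mapsto\tau\cap B$ on faces preserves inclusions and satisfies
$\tau\cap B\subseteq\tau$. It therefore induces a deformation retraction of
$B^+$ to $B^0$.

(b) The vertices outside $B$ induce subcomplexes of $L$ and of $T$ with the same
$1$-skeleton. The first is subdivided by $B^-$. The second is a deformation
retract of $X\setminus B_i$ if $B=B_i$, and of $X\setminus\sigma$ if
$B=\partial\sigma$. Both spaces are nonempty, and $X\setminus B_i$ is connected.
Since $\partial X$ is induced in $T$, the set $\sigma\cap\partial X$ is empty or
a face of $\sigma$. By duality,
$H_1(X,X\setminus\sigma;\Z_2)\cong H^{d-1}(\sigma,\sigma\cap\partial X;\Z_2)=0$.
Hence $X\setminus\sigma$ is connected too.

(c) Use coefficients in $\Z_2$. The map $H_1(\partial X)\to H_1(X)$ is onto by
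Proposition~\ref{p:group}(a), so $H_{d-1}(X)\cong H^1(X,\partial X)$ has
dimension $r-1$. If $T$ has $f$ simplices of dimension $d$, the exact sequence
\[
0\to H_d(X,L)\to H_{d-1}(L)\to H_{d-1}(X)\to0
\]
gives $\dim H_{d-1}(L)=f+r-1$.
\end{proof}

\begin{claim}
\label{c:holes}
There is a bijection $B\mapsto H_B$ from walls to holes such that each set
$O_B:=W(B^+)\cup H_B$ is open and connected.
\end{claim}

\begin{proof}
By~\eqref{e:ad}, $S^d\setminus W(B^0)$ has two components. One of them contains
the connected set $W(B^-)$. Let $C_B$ be the other. Its indicator function
corresponds to the fundamental class $[B]$. Put
\[
H_B:=C_B\setminus W(B^+)=C_B\setminus W .
\]
By Claim~\ref{c:walls}(a) and~\eqref{e:ad}, the set $S^d\setminus W(B^+)$ also
has two components, and the indicator of $C_B$ is not constant on it. So $H_B$
is one of these components; in particular, it is nonempty and connected. It is
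also open and closed in $S^d\setminus W$. Hence it is a hole, and its indicator
corresponds to $[B]\in H_{d-1}(K;\Z_2)$.

Distinct walls are distinct cycles of top dimension in $K$. They therefore have
distinct classes and give distinct holes. By Claim~\ref{c:walls}(c)
and~\eqref{e:ad} there are as many holes as walls, so we have a bijection.

The set $W(B^0)\cup C_B$ is open, being the complement of a closed component.
Its union with $W(B^+)$ is $O_B$, which is thus open. A component of $O_B$
missing the connected set $W(B^+)$ would be a closed subset of the compact set
$H_B$ and also open in $S^d$. This is impossible, so $O_B$ is connected.
\end{proof}

\heading{Second step. Reading off the integers.}
We regard $\alpha_i$ and $\xi_i$ as a basis of $H_1(W(B_i^+))=H_1(B_i)$, now
with integer coefficients.

\begin{claim}
\label{c:integers}
The group $H_1(O_{B_i})$ is infinite cyclic, generated by the image of
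$\alpha_i$.
\end{claim}

\begin{proof}
The holes are disjoint compact sets, and $O_B$ is a neighborhood of $H_B$ with
$O_B\setminus H_B=W(B^+)$. By excision,
$\bigoplus_BH_*(O_B,W(B^+))\to H_*(S^d,W)$ is an isomorphism. Since
$H_2(S^d)=H_1(S^d)=0$, the associated Mayer--Vietoris sequence gives an
isomorphism
\[
\bigoplus_B H_1(W(B^+))\longrightarrow H_1(W)\oplus\bigoplus_B H_1(O_B).
\]
The left side has the basis $\alpha_1,\xi_1,\dots,\alpha_r,\xi_r$, because the
walls $\partial\sigma$ are simply connected. By Proposition~\ref{p:group}(a),
the kernel of the map to $H_1(W)=H_1(X)$ is $\bigoplus_i\Z\alpha_i$. This kernel
is mapped isomorphically onto $\bigoplus_BH_1(O_B)$, and $\alpha_i$ goes to the
summand of $B_i$. The claim follows.
\end{proof}

Define $n_i\in\Z$ by the equation $\xi_i=n_i\alpha_i$ in $H_1(O_{B_i})$.

\heading{Third step. The group $\Gamma_n$ is trivial.}
It remains to check that these integers solve the system.

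\begin{proof}[Proof of Proposition~\ref{p:no}]
By Lemma~\ref{l:nerve}, the composition
$\rho\colon\pi_1(W)\to\pi_1(K)=\Gamma\to\Gamma_n$ is surjective. Up to
conjugation, the homomorphism that it induces on $\pi_1(W(B^+))$ is
\[
\pi_1(W(B^+))\to\pi_1(B^+)=\pi_1(B)\to\Gamma_n .
\]
We claim that this factors through $\pi_1(O_B)$. For $B=\partial\sigma$ it is
trivial. For $B=B_i$ the last arrow sends $\alpha_i$ to $a$ and $\xi_i$ to
$x_i=a^{n_i}$. By Claim~\ref{c:integers} and the definition of $n_i$, the
homomorphism therefore equals
\[
\pi_1(W(B_i^+))\to\pi_1(O_{B_i})\to H_1(O_{B_i})=\Z\alpha_i\to\Gamma_n,
\qquad\alpha_i\mapsto a .
\]

Now add the open sets $O_B$ to $W$ one at a time. Each meets the union of $W$
and the earlier ones exactly in the connected set $W(B^+)$. By the
Seifert--van~Kampen theorem, $\rho$ extends at every step. The final union is
$S^d$ by Claim~\ref{c:holes}. So the surjection $\rho$ factors through
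$\pi_1(S^d)=1$, and $\Gamma_n$ is trivial. By Proposition~\ref{p:group}(c), $n$
solves $\E$.
\end{proof}

\section{Representability outside the metastable range}
\label{s:rational}

Here we prove Theorem~\ref{t:rational}, independently of
Sections~\ref{s:method}--\ref{s:no}. Write $d=k+l+1$. The assumptions say that
$l\ge1$, $k\ge2l$ and $d\ge5$. They imply $k>l$ and $2(l+1)<d$. As
in~\cite{FWZ}, the unknowns will be linking numbers of $l$-spheres with two
$k$-spheres, and the equations will come from Whitehead products. We give each
equation its own closed manifold, which lets us embed the equations separately.

\heading{Bilinear equations.}
The next lemma removes the need to control a linking number exactly.

\begin{lemma}
\label{l:bilinear}
From $p$ one can compute integer bilinear forms $\Phi_1,\dots,\Phi_m$ in
$u=(u_0,\dots,u_n)$ and $v=(v_0,\dots,v_n)$ with the following properties. If
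$p$ has a rational zero, then the forms have a common integer zero with
$u_0=v_0=1$. If they have a common integer zero with $u_0v_0\ne0$, then $p$ has
a rational zero.
\end{lemma}

\begin{proof}
The polynomial $h(V)=(V^2-13)(V^2-17)(V^2-221)$ is a classical example with no
rational root but with a root modulo every positive integer. Let $\bar p(Y,Z)$
be the homogenization of $p(Y)$, and consider the system $\bar p(Y,Z)=0$,
$ZU=h(V)$. A rational zero of $p$ gives an integer solution. A rational solution
has $Z\ne0$, so it gives a rational zero of $p$.

By naming products we make the system quadratic, in unknowns $u_1,\dots,u_n$.
Write its equations as $\sum_{i,j=0}^nc_{ij}u_iu_j=0$ with $u_0=1$. Take the
corresponding forms $\sum c_{ij}u_iv_j$, together with all $u_iv_0-u_0v_i$. An
integer solution gives a common zero with $u=v$. A common zero with
$u_0v_0\ne0$ gives the rational solution $u/u_0=v/v_0$.
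\end{proof}

\heading{Forcing a nonzero linking number.}
We use a complex of Segal and Spie\.z~\cite{SS}; see also~\cite{MTW,ST}. Let $F$
have the vertices $0,\dots,d+2$. Its faces are all sets of size at most $l+2$,
and all sets of size at most $k+1$ that avoid $0$. Put $\tau:=\{0,\dots,l+1\}$
and $F_-:=F\setminus\{\tau\}$. Let $S\subset F_-$ be the $k$-sphere formed by
the proper subsets of $\{l+2,\dots,d+2\}$.

The complex $F_-$ lies in the $d$-sphere $\partial\tau*S$. Fix a $k$-face
$\sigma$ of $S$, and map $\tau$ to the cone over $\partial\tau$ whose apex is
the barycentre of $\sigma$. Apart from its base and apex, this cone lies in open
faces of dimension greater than $k$. We obtain a \emph{standard map} $F\to\R^d$,
whose only double point is a transversal crossing of $\sigma$ and $\tau$.

\begin{lemma}[cf.~\cite{SS,ST}]
\label{l:odd}
For every weakly injective map $g\colon F_-\to\R^d$, the linking number of
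$g|_S$ and $g|_{\partial\tau}$ is odd.
\end{lemma}

\begin{proof}
For a generic PL map $F\to\R^d$, count the crossings of disjoint faces modulo
$2$. During a generic homotopy the count can change only when two disjoint faces
$A,A'$ with $d+1$ vertices in total meet. It then changes by the number of ways
to enlarge $\{A,A'\}$ by one vertex to a pair of disjoint faces.

This number is always $2$. If $0\in A'$, the sizes of $A,A'$ are $(k+1,l+1)$ or
$(k,l+2)$. Exactly one of the faces can be enlarged, by either of the two unused
vertices. If the unused vertices are $0$ and $w$, then exactly one of
$A\cup\{w\}$ and $A'\cup\{0\}$ is a face, and likewise with $A,A'$ exchanged.

So the count is always odd, as it is for the standard map. Extend $g$ over
$\tau$ and perturb it slightly. All crossings of disjoint faces are then between
$\tau$ and $S$.
\end{proof}

Take two copies $F_u,F_v$ of $F$, mapped in the standard way into disjoint
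balls, and mark their parts by the same subscripts. Let $Q\subset\R^d$ be the
complement of the images of the two copies of $F_-$. Let
$\mu_u,\mu_v\in\pi_l(Q)$ be based meridians of $\sigma_u,\sigma_v$.

If $l=1$, we modify the map, and $Q$ with it, by two finger moves in the sense
of Casson. Take a small $k$-sphere crossing the interior of $\sigma_u$
transversally, away from the barycentre. Form its connected sum with $\sigma_u$
along a thin tube that follows the loop $\mu_v$. At a double point the meridians
of the two sheets lie on a torus in the complement. Hence $\mu_u$ now commutes
with $\mu_v\mu_u\mu_v^{-1}$. Do the same with $u$ and $v$ exchanged. By general
position, the second tube misses the homotopy that gives the first relation. The
commutator $[\mu_u,\mu_v]$ then commutes with both $\mu_u$ and $\mu_v$.

In all cases let $J$ be the resulting image of $F_u\sqcup F_v$. This polyhedron
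depends only on $k$ and $d$. Disjoint faces in either copy of $F_-$ have
disjoint images in $J$.

\heading{The complex.}
Each variable gets an oriented $(l+1)$-disk. The disk $\delta(u_0)$ is a small
concentric copy of $\tau_u$ around the crossing point, oriented so that its
boundary represents $\mu_u$. For $i\ge1$, $\delta(u_i)$ is a new disk, attached
to $J$ by gluing its centre to a point of $\sigma_u$. These points are distinct,
and close to but different from the crossing point. The disks $\delta(v_j)$ are
defined in the same way using $F_v$.

Write each $\Phi_q$ as a sum of terms $\pm u_iv_j$, including the two terms
$u_0v_0$ and $-u_0v_0$. Let $M_q$ be the connected sum of copies of
$S^l\times S^l$, one for each term, oriented according to its sign. In the
summand of $\pm u_iv_j$, label the sphere $S^l\times\{*\}$ by $u_i$ and the
sphere $\{*\}\times S^l$ by $v_j$. Join every labelled sphere to the boundary of
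the disk of its label by a new cylinder $S^l\times[0,1]$, respecting
orientations.

Let $K_0$ triangulate the union of $J$, the disks, the manifolds $M_q$ and the
cylinders, so that these pieces and the images of all faces of $F_u,F_v$ are
subcomplexes. It has dimension $k$ and can be computed from $p$.

\heading{From a weakly injective map to a rational zero.}
The next argument is an integral form of the singular Borromean rings
lemma~\cite{ST}. The Arnold relation was used as an obstruction to embeddability
by Arone and Krushkal~\cite{AK}.

\begin{claim}
\label{c:zero}
If there is a weakly injective map $g\colon K_0\to\R^d$, then $p$ has a rational
zero.
\end{claim}

\begin{proof}
Let $u_i$ be the linking number of the images of $\partial\delta(u_i)$ and
$S_u$, and define $v_j$ likewise. By Lemma~\ref{l:odd}, $u_0$ and $v_0$ are odd.

The images of $M_q$, $S_u$ and $S_v$ are pairwise disjoint. So $g$ gives a map
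from $M_q\times S_u\times S_v$ to the space of triples $(z_1,z_2,z_3)$ of
distinct points of $\R^d$. Let $\omega_{ij}$ be the pullback of the generator of
$H^{d-1}(S^{d-1})$ under $(z_i-z_j)/\|z_i-z_j\|$. These classes satisfy the
Arnold relation~\cite{Cohen}
\[
\omega_{12}\omega_{23}+\omega_{23}\omega_{31}+\omega_{31}\omega_{12}=0 .
\]
On our product $\omega_{23}=0$, since $H^{k+l}(S^k\times S^k)=0$. By the
K\"unneth formula, $\omega_{12}$ and $\omega_{31}$ are, up to sign, the products
of the generators of $H^k(S_u)$ and $H^k(S_v)$ with the classes
$\lambda_u,\lambda_v\in H^l(M_q)$ that measure linking with $S_u$ and $S_v$.
Hence $\lambda_u\smile\lambda_v=0$.

The cylinders miss $S_u$ and $S_v$, and $\delta(u_i)$ misses $S_v$. So on a
sphere labelled $u_i$ the classes $\lambda_u,\lambda_v$ take the values $u_i,0$.
Similarly, on a sphere labelled $v_j$ they take the values $0,v_j$. Thus
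$0=\langle\lambda_u\smile\lambda_v,[M_q]\rangle=\pm\Phi_q(u,v)$ for every $q$,
and Lemma~\ref{l:bilinear} applies.
\end{proof}

\heading{From a rational zero to an embedding.}
We need the following form of Hudson's embedding theorem. A map is
\emph{$j$-connected} if it is bijective on $\pi_i$ for $i<j$ and surjective on
$\pi_j$.

\begin{theorem}[\cite{Hudson}]
\label{t:hudson}
Let $M$ be a closed connected PL manifold of dimension $e\le d-3$ that is
$(3e-2d+3)$-connected. Every $(2e-d+1)$-connected map from $M$ to a PL
$d$-manifold is homotopic to a PL embedding into its interior.
\end{theorem}

\begin{claim}
\label{c:embedding}
If $p$ has a rational zero, then $K_0$ PL embeds into $\R^d$.
\end{claim}

\begin{proof}
Fix a common integer zero of the forms with $u_0=v_0=1$. Keep $J$ in its given
position. For $i\ge1$ take a small ball around the point where $\delta(u_i)$ is
attached. By general position, its boundary contains an embedded $l$-sphere that
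misses $\sigma_u$ and winds $u_i$ times around it. Embed $\delta(u_i)$ as the
cone over this sphere, and treat $\delta(v_j)$ in the same way. The boundaries
of all the disks now lie in $Q$, where they are freely homotopic to $u_i\mu_u$
and $v_j\mu_v$. (For $l=1$, multiples mean powers.)

Let $l=1$. We have $[\mu_u^{u_i},\mu_v^{v_j}]=[\mu_u,\mu_v]^{u_iv_j}$ in
$\pi_1(Q)$. As $\Phi_q(u,v)=0$, there is a map of the surface $M_q$ to $Q$ that
sends the labelled circles to the classes $\mu_u^{u_i}$ and $\mu_v^{v_j}$. Free
homotopies in $Q$ extend the map over the cylinders. Outside the two copies of
$F_-$ the complex is $2$-dimensional and $d\ge5$, so general position gives an
embedding.

Let $l\ge2$. For each $q$ embed a wedge $Y_q=S^l\vee S^l$ in $Q$ representing
$\mu_u,\mu_v$. By general position the wedges have regular neighborhoods
$Q_q\subset Q$ that miss each other, $J$ and the disks. Send the spheres of
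$M_q$ labelled $u_i$ and $v_j$ to the first and the second sphere of $Y_q$, with
degrees $u_i$ and $v_j$. The top cell of $M_q$ is attached by the signed sum of
the Whitehead products of its summands. This sum goes to
$\pm\Phi_q(u,v)[\mu_u,\mu_v]=0$ in $\pi_{2l-1}(Y_q)$, so we obtain a map
$M_q\to Q_q$. It is $l$-connected, because both spaces are $(l-1)$-connected and
$u_0=v_0=1$. For $e=2l$ we have
\[
e\le d-3,\qquad 3e-2d+3\le1,\qquad 2e-d+1\le l .
\]
By Theorem~\ref{t:hudson} we may take the map to be an embedding into
$\interior Q_q$.

Map each cylinder starting on $M_q$ to a free homotopy in $Q$ between its ends.
By general position it misses $Y_{q'}$ for $q'\ne q$, so we can push it off
$\interior Q_{q'}$. Now put the cylinders in general position, keeping their
ends fixed. Since $2(l+1)<d$, the only remaining double points are between the
interior of a cylinder and the manifold $M_q$ on which it starts, away from the
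labelled spheres. As $(l+1)+2l\le d$, there are finitely many.

We remove them one at a time by the method of~\cite{PWZ}. Join the two preimages
of a double point by an arc that runs in the cylinder to a point of its end on
$M_q$ and then continues in $M_q$. Choose it to meet only one labelled sphere,
only at that point, and to avoid the other double points. Its image is a circle.
Since $k\le d-3$, this circle bounds an embedded $2$-disk whose interior misses
the image of $K_0$. A small regular neighborhood of the disk is a $d$-ball. Its
preimage is a regular neighborhood of the arc, which is PL homeomorphic to the
star of the chosen point of the end, and so is a cone over its frontier. The
frontier is embedded in the boundary of the ball. Redefining the map as a cone
inside the ball removes the double point and creates no new one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rational}]
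Put $K:=\sd K_0$. A rational zero gives a PL embedding by
Claim~\ref{c:embedding}. A PL embedding gives a good cover by
Theorem~\ref{t:tools}(a). A good cover gives a rational zero by
Theorem~\ref{t:tools}(b) and Claim~\ref{c:zero}.
\end{proof}

\section{Further questions}

Topological $1$-representability is decidable~\cite{TT}. Theorem~\ref{t:main}
leaves two ambient dimensions for which we do not know the answer.

\begin{question}
Is topological $d$-representability decidable for $d=2$ and $d=3$?
\end{question}

Embeddability into $\R^3$ is decidable~\cite{MSTW}. Hence $d=4$ is the limit of
any reduction in which, as here and in~\cite{TT}, the representable instances
are PL embeddable.

\begin{question}
Is topological $4$-representability, or PL embeddability into $\R^4$, decidable
for $2$-dimensional complexes?
\end{question}

This is the pair excluded in Corollary~\ref{c:range}. Section~\ref{s:no} does
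not apply to it, because a $2$-complex cannot separate $\R^4$. In
Section~\ref{s:rational}, general position no longer makes the surfaces and
cylinders disjoint.

\appendix
\section{Proof of Proposition~\ref{p:top}}
\label{a:top}

We use the notation of Sections~\ref{s:method} and~\ref{s:no}, and repeat the
three steps with closed sets in place of open ones. Regard $K$ as a subset of
$S^d$.

By the Jordan--Brouwer theorem, a wall $B$ divides $S^d$ into two components,
each with frontier $B$. The set $K\setminus B$ is connected by
Claim~\ref{c:walls}(b), so it lies in one of them. The other one, $H_B$, is a
component of $S^d\setminus K$. Distinct walls give distinct components, since
the frontiers differ. By Claim~\ref{c:walls}(c) and Alexander duality, there are
no further components. Put $O_B:=H_B\cup B$, a compact set.

The map $(\bigsqcup O_B,\bigsqcup B)\to(S^d,K)$ is a relative homeomorphism of
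compact pairs, so it induces isomorphisms in \v{C}ech cohomology. The associated
Mayer--Vietoris sequence shows that
\[
H^1(K)\oplus\bigoplus_B\check H^1(O_B)\longrightarrow\bigoplus_BH^1(B)
\]
is an isomorphism. Classes from $K$ vanish on $\alpha_i$ by
Proposition~\ref{p:group}(a). Hence some class in $\check H^1(O_{B_i})$ takes
the value $1$ on $\alpha_i$. Let $n_i$ be its value on $\xi_i$, and represent it
by a map $h_i\colon O_{B_i}\to S^1$.

Let $Z$ be an aspherical CW complex with fundamental group $\Gamma_n$, and let
$f\colon K\to Z$ induce the quotient map $\Gamma\to\Gamma_n$. On a wall
$\partial\sigma$ the map $f$ is null-homotopic. On $B_i$ it is homotopic to
$h_i$ followed by a loop representing $a$, because the two maps agree on
fundamental groups up to conjugation. These homotopies take place in a finite
subcomplex of $Z$. By Borsuk's homotopy extension theorem, $f|_B$ extends over
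$O_B$ for every wall $B$. The extensions combine with $f$ to a map $S^d\to Z$.
Hence $\Gamma_n$ is trivial, and $n$ solves $\E$ by
Proposition~\ref{p:group}(c). \qed

\end{document}
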